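# Rasmussen's invariant does not detect exotic 4-spheres built from zero surgeries

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a knot with the same 0-surgery as a slice knot has vanishing Rasmussen invariant over every field. Hence the Manolescu–Piccirillo strategy for finding an exotic 4-sphere cannot succeed with the $s$-invariant. We also prove Rasmussen's genus bound in every homotopy 4-sphere that has a handle decomposition without 1-handles. Both results follow from one genus bound for manifolds obtained from $S^4$ by surgery on disjoint circles and 2-spheres.

## 1. Introduction

Manifolds and surfaces are smooth and oriented, and $X^\circ$ denotes $X$ minus an open ball. We write $s=s_{\mathbb F}$ for Rasmussen's invariant over a field $\mathbb F$ [Ra, BW, MTV].

Freedman, Gompf, Morrison and Walker [FGMW] proposed detecting an exotic 4-sphere $\Sigma$ by a knot that is slice in $\Sigma^\circ$ and has $s\ne0$. Manolescu and Piccirillo [MP] observed that it suffices to find knots with
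$$K\text{ slice},\qquad S^3_0(K)\cong S^3_0(K'),\qquad s(K')\neq0. \tag{1}$$

**Previous results.**

- The bound $|s(K)|\le 2g$ holds in Gluck twists. More generally, it holds when $\Sigma^\circ$ embeds in both $\#n\mathbb{CP}^2$ and $\#n\overline{\mathbb{CP}}^2$ [MMSW]; see also [RW].
- Nakamura [N] excluded (1) for the family of examples in [MP]. He also excluded it for special RBG links satisfying a framing condition, assuming an inequality since proved by Ren [Re]. He gave infinite families beyond the reach of his method and left (1) open.
- Dunfield and Gong [DG] generated about 500,000 pairs of knots with the same 0-surgery, partly in search of such examples.

A proof that $s$ vanishes on knots slice in any homotopy ball was claimed in [KM] and later withdrawn. The survey [Ma] lists that question as open.

**New results.**

**Theorem A.** *Let $X$ be obtained from $S^4$ by surgery on a disjoint union of framed circles and 2-spheres, and suppose $H_2(X;\mathbb F)=0$. If a link $K\subset\partial X^\circ$ bounds a surface $F\subset X^\circ$ without closed components, then*
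$$s_{\mathbb F}(K)\le 1-\chi(F).$$
*In particular, $|s_{\mathbb F}(K)|\le 2g(F)$ when $K$ is a knot.*

The 2-spheres may be knotted and linked. The last assertion follows by applying the first to both orientations of $X$.

**Theorem B.** *If $K$ is slice and $S^3_0(K)\cong S^3_0(K')$, then $s_{\mathbb F}(K')=0$ for every field $\mathbb F$. More generally, if $K$ is a link bounding disjoint disks in $B^4$, and $K'$ is a link with the same number of components and the same 0-surgery, then every component of $K'$ has $s_{\mathbb F}=0$.*

Thus (1) has no solutions.

**Theorem C.** *The inequality of Theorem A holds in:*

1. *every homotopy 4-sphere with a handle decomposition without 1-handles, or without 3-handles;*
2. *the boundary of every 5-dimensional 2-handlebody $N$ with $H_2(N;\mathbb F)=0$.*

These theorems do not say that the spheres are standard or that $K'$ is slice. They do not cover all homotopy spheres, the $\#n\mathbb{CP}^2$ version of (1), or refinements of $s$. Exotic 4-spheres have very recently been announced (see [CC]); we neither use nor assess that work.

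**Proof of Theorems B and C from Theorem A.** Suppose $X$ is obtained using $r$ circles and $r'$ spheres, and that their linking matrix has rank $\rho$ over $\mathbb F$. Then $\chi(X)=2+2r-2r'$ and $b_1(X;\mathbb F)=r'-\rho$. Hence
$$H_2(X;\mathbb F)=0\iff \rho=r. \tag{2}$$

Let $E$ be the exterior of a family $D$ of disjoint slice disks in $B^4$. Let $W$ be obtained from $E$ by attaching 2-handles along curves that are linearly independent in $H_1(E;\mathbb F)$. The double of $E$ is surgery on the 2-link $D\cup-D\subset S^4$. The double $\partial(W\times I)$ is obtained from it by surgery on the attaching curves. By (2), Theorem A applies to the double of $W$.

If $W=\Sigma^\circ$, this double is $\Sigma\#-\Sigma$. The sum can be formed away from any given ball and surface, so the inequality holds in $\Sigma$.

For Theorem B, let $D$ slice $K$, and attach the 2-handles along the 0-framed meridians of $K'$ in $\partial E\cong S^3_0(K')$, as in [N]. Then $\partial W=S^3$, and the cocores are slice disks for $K'$ or its mirror.

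For C(1), turn the decomposition over if necessary, so that $\Sigma^\circ$ has only 0-, 1- and 2-handles. A 1-handlebody is the exterior of trivial disks, so the above applies. For C(2), $\partial N$ is obtained by surgery on a trivial 2-link and on the attaching circles of the 2-handles. ∎

**Further consequences.**

- If 0-surgery on an $n$-component link is $\#^nS^1\times S^2$, each component has $s=0$. So $s$ of the components cannot disprove the generalized Property R conjecture.
- A fibered knot whose closed monodromy extends over a handlebody has $s=0$. Indeed, the handlebody bundle with one more 2-handle is a homotopy ball without 3-handles in which the knot is slice [CG].
- Kawauchi's rational ball is a punctured surgery on $S^1\times S^3$ along twice a generator [Le]. Knots slice in it therefore have $s_{\mathbb F}=0$ when $\operatorname{char}\mathbb F\neq2$. These include the $(p,1)$-cables and untwisted Whitehead doubles of all strongly negative amphichiral knots.

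**Outline.** Cutting $F$ along handles gives a cobordism in $S^3\times I$ from $K$ to a simple link $L$ encircled by meridional *belts*. The belts can be removed after inserting the dual Rozansky projector $Q$. This gives a class in $Kh(L;Q)$, and the genus bound follows if that class comes from $Kh(L)$.

In §4 we show that it does, provided certain operators on $Q$ kill it coherently. We force this by adding many parallel copies of the 2-spheres, each with its own Batson–Seed parameter. The fact that these copies miss $F$ is recorded by cohomology on a non-separated parameter space (§5).

The ingredients taken from elsewhere are the deformation of [BS] (see also [GH]), the projector of [Ro] (see also [H]), and the use of belts with projectors in [SZ]. Passing to the double is modelled on [DLVW], and Step 4 of §6 on tensor-nilpotence arguments [T]. The dependence on the characteristic found in [LZ] suggested the hypothesis on $H_2(X;\mathbb F)$.

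## 2. Conventions

Let $\Bbbk=\mathbb F[t]$ and $V=\Bbbk[x]/(x^2-tx)$, with counit $\epsilon(1)=0$, $\epsilon(x)=1$. We use Bar-Natan's category of dotted cobordisms for $V$ [BN], and write $Kh$ for the resulting homology. Bidegrees are $(h,q)$. Dots and $t$ have $q=-2$, and $1,x\in V$ have $q=1,-1$. The dot at a point $p$ is $x_p$. The *through-degree* of a crossingless tangle is the number of arcs joining its bottom to its top.

We use the following standard facts.

**(F1)** Morphism modules are free of finite rank over $\Bbbk$. Between crossingless tangles without circles they lie in degrees $q\le0$, and in degree 0 there are only scalar multiples of identities.

Hence, for $(m,m)$-tangles, the multiplicity of the identity tangle defines an additive functor $\Theta$ to graded vector spaces. It kills dots, $t$, and tangles of through-degree less than $m$. If $Y$ is a bounded complex and $\Theta Y$ is acyclic, Gaussian elimination makes $Y$ equivalent to a complex of tangles of through-degree less than $m$.

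**(F2)** A saddle joining arcs through $p$ and $p'$, followed by the reverse saddle, equals $x_p+x_{p'}-t$.

**(F3)** Shade diagrams in checkerboard fashion. Put $\tilde x_p=x_p$ if the region to the left of the oriented strand at $p$ is white, and $\tilde x_p=t-x_p$ otherwise. The module $Kh(L)[t^{-1}]$ is a sum of rank-one joint eigenspaces, one for each assignment of an eigenvalue $0$ or $t$ of $\tilde x$ to the components.

Call a homogeneous element of $Kh(L)$ a *Lee class* if it localizes to a nonzero element of the eigenspace where every $\tilde x$ equals $t$. Then
$$s(L)=1+\max\{q(\kappa):\kappa\text{ is a Lee class}\}.$$
A cobordism $S$ without closed components induces a map of degree $\chi(S)$. If we put one dot $\tilde x$ on each component that misses the incoming link, the map takes Lee classes to Lee classes [Ra, Proposition 4.1; BW; MTV].

**(F4)** We have $s(L\sqcup L')=s(L)+s(L')-1$. The $2n$-component unlink has $s=1-2n$. So does the positive torus link $T(2n,2n)$ with $n$ components reversed, over every field [Re, Theorem 1.1].

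## 3. Weighted complexes

Give each component $\ell$ of an oriented tangle diagram $T$ a *weight* $w_\ell$. This is a linear form, possibly zero, in polynomial variables of bidegree $(2,2)$.

At a crossing $c$, name the strands $\ell,\ell'$ so that rotating $\ell$ counterclockwise onto $\ell'$ sweeps the black quadrants. Put $\omega_c=w_\ell-w_{\ell'}$. Let $e_c$ be the saddle from the oriented resolution to the other resolution, and let $e_c^*$ be its reverse. Place the oriented resolution in bidegree $(0,0)$, and the other in bidegree $\pm(1,1)$ according to the sign of $c$. Define
$$d_c=\lambda_ce_c+\mu_ce_c^*,\qquad 
(\lambda_c,\mu_c)=\begin{cases}(1,\omega_c)&c\text{ positive},\\(\omega_c,1)&c\text{ negative}.\end{cases}$$
Let $C(T)$ be the tensor product over all crossings.

Thus $d_c$ is the usual saddle plus $\omega_c$ times the backward saddle. Up to grading shifts, it is independent of orientations. At weight zero, $C(T)$ is the usual complex without the $q$-shift by the writhe. We restore that shift when discussing Lee classes.

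Put $\tau_c=e_ce_c^*+e_c^*e_c$. By (F2),
$$\tau_c=\tilde x_{\ell,\rm in}-\tilde x_{\ell,\rm out}=-(\tilde x_{\ell',\rm in}-\tilde x_{\ell',\rm out}). \tag{3}$$
Hence $d^2=\sum\omega_c\tau_c$ telescopes to a weighted sum of dots at the endpoints of $T$. It vanishes if all endpoints have weight zero. Moreover, $\operatorname{Hom}(C(T),C(T'))$ is a complex whenever the boundary data agree.

**Lemma 3.1.** *Let $T,T'$ be the two sides of a Reidemeister II or III move, on $m$ strands. Then $\operatorname{Hom}(C(T),C(T'))$ is homotopy equivalent to $\operatorname{End}(1_m)\otimes\mathbb F[w]$ with zero differential. The class of $1$ is a homotopy equivalence, and reduces to the usual one at $w=0$.*

*Proof.* At $w=0$ this holds because $T$ and $T'$ are isotopic braids and braid complexes are invertible. Apply the homological perturbation lemma to the terms containing $w$. The series is finite, since these terms and the contracting homotopy both lower the cube degree. The transferred differential vanishes because $\operatorname{End}(1_m)\otimes\mathbb F[w]$ lies in even $h$-degrees.

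Compose the class of $1$, in either order, with the corresponding class from $T'$ to $T$. The result has bidegree $(0,0)$, so it is a scalar multiple of the identity. Setting $w=0$ shows that the scalar is nonzero. ∎

There is also a *crossing change map* $\psi_c$. It is $1$ on the 0-resolution of the source crossing and $\omega_c$ on its 1-resolution. It commutes with the differentials, and changing a crossing twice gives $\omega_c$.

## 4. Projectors and belts

### 4.1. The projectors

Let $TL_n$ be the additive category of crossingless $(2n,2n)$-tangles. Endpoints are oriented alternately, and juxtaposition denotes stacking, read from right to left. Let $a,b$ range over crossingless matchings, viewed as tangles from $0$ to $2n$ points. Let $\bar a$ be the reflection of $a$, with its grading shifted so that
$$\operatorname{Hom}(Za,Y)=\operatorname{Hom}(Z,Y\bar a). \tag{4}$$

Put $G=\bigoplus_a a\bar a$. The units of (4), each consisting of $n$ saddles, give $\eta:1\to G$. Let
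$$Q=(G\to GG\to GGG\to\cdots)$$
be the cobar complex, starting in degree 0. Its differential is the alternating sum of insertions of $\eta$. We also write $\eta$ for the chain maps from $1$ to $Q$ and to its powers.

The maps $b\to Gb$ and $\bar b\to\bar bG$ are split injective by adjunction. The usual extra degeneracy therefore shows that
$$b\to Qb\quad\text{and}\quad\bar b\to\bar bQ\quad\text{are homotopy equivalences}. \tag{5}$$
Dually, the bar complex $P\to1$ is bounded above, has terms of through-degree 0, and satisfies $Pb\simeq b$.

Below, a *finite complex* is a finite sum of shifted tangles with an $\mathbb F[w]$-linear differential. The same statements hold without $w$.

**Lemma 4.1.**

1. *Let $Z,Z'$ be finite complexes such that no $\operatorname{Hom}(Za,Z'b)$ has homology in negative $h$-degree. Then neither does $\operatorname{Hom}(ZQ,Z'Q)$. In $h$-degree 0, the assignment $f\mapsto(fa)_a$ identifies its homology with the families of homotopy classes $Za\to Z'a$ that are natural in $a$.*
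2. *The maps $\eta Q,Q\eta:Q\to QQ$ are homotopic equivalences. For $\rho\in H^*\operatorname{End}(Q)$ we have $\rho Q\simeq Q\rho$. The even part $R$ of $H^*\operatorname{End}(Q)$ is commutative.*

*Proof.* Let $Y$ be a bounded-below complex with terms of through-degree 0. For any complex $Z$, precomposition with $\eta$ is a quasi-isomorphism
$$\operatorname{Hom}(ZQ,Z'Y)\to\operatorname{Hom}(Z,Z'Y). \tag{6}$$
For a single term $Y=a\bar b$, this follows from (4) and (5). The general case follows by writing $Y$ as the inverse limit of its finite quotient complexes.

By (4), $\operatorname{Hom}(Z,Z'Q)$ is the Hochschild cochain complex of the category of matchings, with coefficients in $(a,b)\mapsto\operatorname{Hom}(Za,Z'b)$. Filter it by Hochschild degree. The first page lies in the first quadrant, which gives (1).

By (6) and Yoneda's lemma, $Q\eta$ is an equivalence. Also by (6), maps from $Q$ or $QQ$ to $QQ$ are determined by their restrictions to $1$. This gives $\eta Q\simeq Q\eta$, and then $\rho Q\simeq Q\rho$. Even operators on different factors commute, so $R$ is commutative. ∎

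### 4.2. Two ways to remove a belt

Let $B=B_n$ be the weighted complex of $2n$ vertical strands of weight 0, encircled by a belt of weight $w$. Let $O$ be the complex obtained by changing $2n$ crossings so that the circle lies over the strands. Write $x$ for the dot at the leftmost point of the circle.

The crossing change maps give
$$\psi:O\to B,\qquad\psi':B\to O,\qquad\psi\psi'=\psi'\psi=w^{2n},$$
after adjusting a sign. Both have bidegree $(2n,2n)$. Sliding the circle off to the left gives an equivalence $\alpha:O\to V\otimes1[w]$. All these maps commute with $x$.

Reversing the orientation of the belt gives isomorphic data, with the same $w$ and $x$. This is because $\omega_c$ is independent of orientations, and each arc of the belt has $n$ crossings of each sign.

We will use the following consequence of (F1).

> $(*)$ If $Z$ is a crossingless tangle without circles, an endomorphism of $V\otimes Z[w]$ of bidegree $(2j,2j)$ that commutes with $x$ is a scalar multiple of $w^j$.

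**Lemma 4.2.** *There is a homotopy equivalence $\beta:BQ\to V\otimes Q[w]$ of bidegree $(0,0)$ with the following properties, all up to homotopy.*

1. *It commutes with $x$ and with $R$.*
2. *For each matching $a$, the map $\beta a$ is a nonzero multiple of the map that slides the belt off $a$.*
3. *We have $\beta\psi\alpha^{-1}=w^ng$ and $\alpha\psi'\beta^{-1}=w^ng^{-1}$, where*
$$g=g(x,w)=1+\sum_{l=1}^n(v_l+u_lx)w^{-l},\qquad u_l,v_l\in R,$$
*is a unit of $(R\otimes_\Bbbk V)[w^{-1}]$.*
4. *The elements $v_l$ and $tu_l$ are nilpotent.*

*Proof.* Reidemeister II moves give equivalences $\beta_a:Ba\to V\otimes a[w]$ commuting with $x$. By $(*)$, $\beta_a\psi\alpha^{-1}$ is a multiple of $w^n$. It is nonzero, since $\psi$ becomes invertible when $w$ does. Rescale $\beta_a$ so that it equals $w^n$.

Then $w^{2n}\beta_a\simeq w^n\alpha\psi'$, and the right side is natural in $a$. The homology of $\operatorname{Hom}(Ba,V\otimes b[w])$ is $\operatorname{End}_\Bbbk(V)\otimes\operatorname{Hom}(a,b)[w]$. It has no $w$-torsion, so the $\beta_a$ are natural. Lemma 4.1 now gives $\beta$, a homotopy inverse, and commutation with $x$.

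The two composites in (3) have $h$-degree $2n$ and commute with $x$. They therefore lie in $(R\otimes V)[w]$. They have degree at most $n$ in $w$, because $R$ lies in nonnegative $h$-degrees. Their leading coefficients are 1, by restriction to matchings. Their product is $w^{2n}$. This proves (3).

The map $w^{2n}\beta\simeq w^ng\,\alpha\psi'$ commutes with $R$. The homology of $\operatorname{Hom}(BQ,V\otimes Q[w])\simeq\operatorname{End}(V\otimes Q[w])$ has no $w$-torsion, so $\beta$ commutes with $R$.

Finally, the nonconstant coefficients of an invertible polynomial over a commutative ring are nilpotent. Setting $x=0$ and $x=t$ gives (4). ∎

Let $\mathfrak a\subset R$ be the ideal generated by all $u_l$ and $v_l$.

### 4.3. A lifting criterion

Homological functors below are summed over all grading shifts. For a finite complex $Y$, we regard $Y/w^N$ as a bounded complex of tangles.

**Lemma 4.3.** *Let $m\ge1$. Let $\Phi$ be a homological functor on bounded complexes over $TL_m$ that vanishes on tangles of through-degree less than $2m$. Put $\pi=\epsilon\alpha\psi':B_m\to1[w]$. Then $\pi$ induces a surjection $\Phi(B_m/w)\to\Phi(1)$.*

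*Proof.* Write $B=B_m$. We first compute the homology of $\Theta(B/w)$. Filter by the resolutions of the $2m$ crossings on the lower arc of the belt.

If two adjacent crossings are resolved differently, there is either a cap on the bottom endpoints or a cup that slides past the upper arc. Such a term contributes nothing. Each of the two constant resolutions is a braid with a kink, and contributes one dimension. So the homology has dimension at most two.

Its graded Euler characteristic is the eigenvalue of a belt on the Jones–Wenzl idempotent, namely $q^{2m+1}+q^{-2m-1}$ [Li, Chapter 14]. It therefore has a basis $e_\pm$ with $q(e_\pm)=\pm(2m+1)$ and even $h$-degrees. By perturbation, $H(\Theta B)$ is free over $\mathbb F[w]$ on lifts of $e_\pm$.

The map $\psi\alpha^{-1}:\mathbb F[w]\{1,x\}\to H(\Theta B)$ is injective. The image of $x$ has bidegree $(2m,2m-1)$, so it is a nonzero multiple of $w^{2m}e_-$. Thus $q-h=-1$ on $e_-$. The image of $1$ has $q-h=1$ and $q=2m+1$, so it is a nonzero multiple of $e_+$.

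Let $\iota,\iota':1[w]\to B$ be the restrictions of $\psi\alpha^{-1}$ to the summands $1$ and $x$. Then
$$\pi\iota\simeq0,\qquad\pi\iota'\simeq w^{2m}.$$
In particular $\pi(e_-)$ is a nonzero scalar. Hence $\pi$ extends to a map $\operatorname{Cone}(\iota)\to1[w]$ whose reduction modulo $w$ is a quasi-isomorphism after applying $\Theta$. By (F1), $\Phi$ takes this reduction to an isomorphism. Filtering by powers of $w$ gives the same conclusion modulo $w^N$.

Put $M=\Phi(1)$. We obtain $\mathbb F[w]$-linear exact sequences, compatible as $N$ varies:
$$\Phi(B/w^N)\xrightarrow{\ \pi\ }M[w]/w^N\xrightarrow{\ \xi_N\ }M[w]/w^N.$$
Since $w^{2m}$ factors through $\pi$, we have $w^{2m}\xi_N=0$. For $N=2m+1$, this says that the image of $\xi_N$ is divisible by $w$. Hence $\xi_1=0$. ∎

Let $L$ be a link diagram with a box on $2n$ alternately oriented strands. Write $Kh(L;Y)$ for the homology with the complex $Y$ inserted in the box, totalized using direct sums. The diagram may have other boxes, already filled with complexes.

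Let $\rho_1,\dots,\rho_{2n}$ be positive powers of the $2n$ generators $u_l,v_l$, represented by chain maps. Let $J_\nu=\operatorname{Cone}(\rho_\nu)[-1]\to Q$ be their fibers. Put
$$J=J_1\cdots J_{2n}\longrightarrow Q^{2n}.$$

**Proposition 4.4.** *The map $Kh(L;PQJ)\to Kh(L;QJ)$ is an isomorphism.*

*Proof.* Let $P'=\operatorname{Cone}(P\to1)$ and $\Psi(Z)=Kh(L;P'ZQJ)$. The ring $R$ acts on $\Psi(Z)$ through the displayed $Q$.

The ideal $\mathfrak a$ acts nilpotently. To see this for $\rho_\nu$, filter all factors of $J$ other than $J_\nu$ by their two copies of $Q$. On the homology of each subquotient, $\rho_\nu^2=0$, by Lemma 4.1(2) and the long exact sequence of $J_\nu$.

We show that $\Psi(Z)=0$ for every crossingless $Z$, by induction on its through-degree $2m$. The case $Z=1$ is the proposition. For $m=0$, use $P'a\simeq0$.

For $m>0$, discard circles and write $Z=Z_1Z_2$, where $Z_2$ goes from $2n$ to $2m$ points by caps. By induction, Lemma 4.3 applies to $\Phi(Y)=\Psi(Z_1YZ_2)$.

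Reidemeister II moves give an equivalence $\zeta:B_mZ_2\to Z_2B_n$. By $(*)$,
$$\alpha_n\psi_n'\zeta\psi_m\alpha_m^{-1}=c\,w^{n+m},\qquad c\in\mathbb F^\times.$$
Hence $c\,w^{n+m}\alpha_m\psi_m'\simeq w^{2m}\alpha_n\psi_n'\zeta$. Append $Q$ and precompose with the equivalence $\zeta^{-1}\beta^{-1}$. The homology of $\operatorname{End}(V\otimes Z_2Q[w])$ has no $w$-torsion, so
$$c\,\alpha_m\psi_m'\zeta^{-1}\beta^{-1}=w^mg^{-1}$$
as endomorphisms of $V\otimes Z_2Q[w]$ up to homotopy.

At $w=0$, the right side is the coefficient of $w^{-m}$ in $g^{-1}$, which lies in $\mathfrak a\otimes V$. So the surjection of Lemma 4.3 has image inside $\mathfrak a\Psi(Z)$. Thus $\Psi(Z)=\mathfrak a\Psi(Z)$, and nilpotence gives $\Psi(Z)=0$. ∎

## 5. A non-separated parameter space

Color link components by $0,1,\dots,k$. Give color $i$ the weight $w_i$, with $w_0=0$.

A *height function* is a surjection $\sigma:\{0,\dots,k\}\to\{0,\dots,|\sigma|\}$ with $\sigma(0)=0$. For a colored diagram $T$, form $T_\sigma$ by putting the strand of greater height on top at each crossing. Crossings between equal heights are unchanged. The three strands in a Reidemeister III move remain linearly ordered. So every Reidemeister move of $T$ gives one of $T_\sigma$.

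Take one copy $U_\sigma$ of $\mathbb A^k=\operatorname{Spec}\mathbb F[w_1,\dots,w_k]$ for each $\sigma$. Glue $U_\sigma$ to $U_{\sigma'}$ by the identity over the open set where
$$w_i\ne w_j\quad\text{for all }i,j\text{ with}\quad\operatorname{sgn}(\sigma(i)-\sigma(j))\ne\operatorname{sgn}(\sigma'(i)-\sigma'(j)).$$
This gives a smooth non-separated scheme $\mathcal S$. For $k=1$ it is the line with two origins. Let $o$ be the origin of the chart $\sigma\equiv0$. It lies in no other chart.

All intersections of charts are affine. Hence the finite Čech complex computes hypercohomology $\mathbb H$ of complexes of quasi-coherent sheaves.

For a crossing $c$, let $\mathcal S_c^\pm$ be the union of the charts in which $c$ has sign $\pm$. On their intersection, $\omega_c$ is invertible. Glue the positive crossing complex to the negative one by $\psi_c$. This is the identity on the oriented resolution and $\omega_c$ on the other, which is thereby twisted by a line bundle $\mathcal L_c$.

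Tensoring over the crossings gives $\mathcal C(T)$, whose restriction to $U_\sigma$ is $C(T_\sigma)$. We grade it by $h-q$, so that the $w_i$ have degree zero. For a link diagram, $\mathcal C(T)$ is a complex of flat quasi-coherent sheaves, and its fiber at $o$ computes $Kh(T)$.

**Lemma 5.1.** *A movie of a colored oriented cobordism from $T$ to $T'$ gives a zigzag of chain maps from $\mathcal C(T)$ to $\mathcal C(T')$, whose backward arrows are quasi-isomorphisms. At $o$ it induces a nonzero multiple of the usual cobordism map. It commutes strictly with dots at points that no move touches.*

*Proof.* Morse moves and Reidemeister I moves involve one color, and the usual formulas apply.

For a move of type II or III, let $\mathcal H$ be the Hom complex of sheaves between the two local tangles. By Lemma 3.1, it has no negative cohomology. Its zeroth cohomology is a line bundle $\mathcal L$, locally generated by homotopy equivalences. Truncation and evaluation give quasi-isomorphisms
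$$\mathcal L\otimes\mathcal C(T)\longleftarrow(\tau_{\le0}\mathcal H)\otimes\mathcal C(T)\longrightarrow\mathcal C(T').$$
Indeed, on each chart $\tau_{\le0}\mathcal H$ is the sum of $\mathcal L$ and a contractible complex.

It remains to trivialize $\mathcal L$. View the local tangles as braids, ignoring orientations. The functor $\Theta$ keeps only their identity resolutions, twisted by line bundles $\mathcal N$ and $\mathcal N'$. It takes equivalences to isomorphisms, so $\mathcal L\cong\mathcal N^{-1}\otimes\mathcal N'$.

Here $\mathcal N$ is the product of the $\mathcal L_c$ over crossings whose strands run in opposite directions along the braid, and similarly for $\mathcal N'$. In a type II move, the two crossings have opposite signs in every chart, so their line bundles are inverse. In a type III move, corresponding crossings have equal signs in every chart, so their line bundles are isomorphic. In both cases $\mathcal N\cong\mathcal N'$. ∎

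The *Koszul complex* of a list of commuting operators will mean their iterated fiber. It projects to the original complex.

**Lemma 5.2.** *Consider a list of operators $\tilde x_p-\tilde x_{p'}$, where each pair $p,p'$ lies on one component of the link $T$. Every class in $\mathbb H(\mathcal S,\mathcal C(T))$ lifts to their Koszul complex.*

*Proof.* The operator $\tau_c$ has null-homotopy $e_c^*/\lambda_c$ on $\mathcal S_c^+$ and $e_c/\mu_c$ on $\mathcal S_c^-$. On the intersection, their difference is $[d,N_c]/\omega_c$, where $N_c$ projects to the unoriented resolution of $c$.

These operators form a Čech null-homotopy of $\tau_c$ that commutes with all dots. By (3), each operator in the list therefore acts as zero on the hypercohomology of the Koszul complex of the preceding ones. Lift one step at a time. ∎

For $i\ge1$, let $\mathcal S_i^{\rm low}$ and $\mathcal S_i^{\rm up}$ be the unions of the charts with $\sigma(i)=0$ and $\sigma(i)>0$. The complement $D_i$ of $\mathcal S_i^{\rm up}$ is the divisor $w_i=0$ in $\mathcal S_i^{\rm low}$. The sequence
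$$0\to\mathcal O\to\mathcal O(D_i)\to\mathcal O_{D_i}\to0,$$
with quotient trivialized by $1/w_i$, gives a morphism $\theta_i:\mathcal O_{D_i}\to\mathcal O[1]$.

The $D_i$ meet transversely in the single point $o$. Let $\theta\in H^k(\mathcal S,\mathcal O)$ be the composite
$$\mathcal O\to\mathcal O_o=\bigotimes_i\mathcal O_{D_i}\xrightarrow{\ \otimes\theta_i\ }\mathcal O[k].$$

**Lemma 5.3.** *The class $\theta$ is nonzero.*

*Proof.* It is the image of the nonzero local cohomology class $[1/(w_1\cdots w_k)]\in H^k_o(\mathcal S,\mathcal O)$. We construct a left inverse to $H_o^k\to H^k$.

Let $I^\bullet$ be a flasque resolution of $\mathcal O_{\mathbb A^k}$. Its pullback under the local isomorphism $\mathcal S\to\mathbb A^k$ is a flasque resolution of $\mathcal O_{\mathcal S}$. For a global section $f$ of the pullback, put
$$\operatorname{Tr}f=\sum_\sigma(-1)^{|\sigma|}f|_{U_\sigma}\in\Gamma(\mathbb A^k,I^\bullet).$$
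This is a chain map, and it is the identity on sections supported at $o$. It suffices to show that $\operatorname{Tr}f$ is always supported at the origin.

At any other point of $\mathbb A^k$, partition the colors into clusters on which the $w_i$ are equal. Some cluster does not contain 0. The germ of $f|_{U_\sigma}$ depends only on the weak orders that $\sigma$ induces on the clusters. Fix these orders.

Height functions index the cells of $[0,\infty)^k$ cut out by $y_i=y_j$ and $y_i=0$, and the cell of $\sigma$ has dimension $|\sigma|$. So the sum of $(-1)^{|\sigma|}$ over height functions with the given orders is the compactly supported Euler characteristic of the union of their cells.

This union is a product over clusters. A cluster not containing 0 contributes a factor
$$\{0\le y_1<\dots<y_m\}\cong[0,\infty)\times(0,\infty)^{m-1},$$
whose compactly supported Euler characteristic is zero. Thus the germ of $\operatorname{Tr}f$ vanishes. ∎

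## 6. Proof of Theorem A

### Step 1. A colored cobordism

Let $\gamma_1,\dots,\gamma_r$ be the circles, and let $M$ be the result of surgery on them alone. By general position, the deleted ball and $F$ miss the circles created by surgery on the 2-spheres. So we may regard them as lying in $M$, disjoint from those spheres. If $r=0$, the theorem is Rasmussen's bound. Assume $r\ge1$.

By (2), we can choose spheres $A_1,\dots,A_r$ among the given ones so that the matrix $p_{ij}=\operatorname{lk}(A_i,\gamma_j)$ is invertible over $\mathbb F$.

Circles in $S^4$ are standard. Join the $\gamma_j$ by arcs missing the spheres, and remove a thin regular neighborhood. What remains is $\natural^rS^2\times D^2$, and it contains the $A_i$. Present it as $B^4$ with 2-handles on a 0-framed unlink $\mathsf b_1,\dots,\mathsf b_r$.

Then $M$ is obtained by adding 2-handles along meridians $\mathsf m_j$ of the $\mathsf b_j$, and a 4-handle. Only the parity of the framing of $\mathsf m_j$ matters, so take it to be $0$ or $+1$. The sphere $A_i$ passes algebraically $p_{ij}$ times over $\mathsf b_j$, and does not pass over any $\mathsf m_j$.

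Place the deleted ball inside the 0-handle, and push $F$ off the 4-handle. Since $F\cdot A_i=0$ and $\det(p_{ij})\ne0$, the surface $F$ meets the cocore of $\mathsf m_j$ in equally many points of each sign, say $n_j$. We may assume $n_j\ge1$. Put $n=\sum n_j$.

Let $k$ be a large multiple of $r$, to be fixed in Step 4. Extend $A_1,\dots,A_r$ periodically to disjoint parallel copies $A_1,\dots,A_k$, all missing $F$. Extend $p_{ij}$ accordingly. Give $A_i$ color $i$ and $F$ color 0.

Make the surfaces meet the 2-handles in parallel copies of the cores, and delete those disks. This leaves a colored cobordism in $S^3\times I$ from $K$ to a link
$$\Lambda=L\cup\text{belts},\qquad L=L_1\sqcup\dots\sqcup L_r.$$
Here $L_j$ is an unlink or $T(2n_j,2n_j)$, with $n_j$ strands in each direction. The belts are the parallel copies of the $\mathsf b_j$. By (F4),
$$s(L)=1-2n. \tag{7}$$

After an isotopy, the strands of each $L_j$ are oriented alternately. Put a box on them directly below the belts. Arrange the belts so that, moving up from the box, their colors occur in the order $1,2,\dots,k,0$.

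### Step 2. A global class

Choose a Lee class $\kappa\in Kh(K)$ with $q(\kappa)=s(K)-1$. Since $K$ has color 0, this defines a class $\kappa\otimes1\in\mathbb H(\mathcal S,\mathcal C(K))$.

Mark the leftmost point of each belt. The *dot differences of color $i$* are the operators $\tilde x_p-\tilde x_{p'}$ for marked points of color $i\ge1$.

Order the critical points of the cobordism by index. Read backwards from $\Lambda$, it begins by adding small split circles and then attaching bands. Each color $i\ge1$ is a connected surface. So we can select a tree of bands joining all its circles into one knot, and attach the selected bands first. Call the resulting link $\Lambda'$.

Draw these bands away from the marked points. The movie from $\Lambda'$ to $\Lambda$ cuts the bands, retracts them, and caps the small circles. It does not touch the marked points.

Carry $\kappa\otimes1$ to $\Lambda'$ by Lemma 5.1. Lift it to the Koszul complex of all dot differences by Lemma 5.2. Then carry the lift to $\Lambda$. We obtain a class $z_0$ in the hypercohomology of the Koszul complex on $\mathcal C(\Lambda)$. Its projection, restricted to $o$, is a nonzero multiple of the image of $\kappa$ under the cobordism. Denote this restriction by $\kappa_\Lambda\in Kh(\Lambda)$.

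### Step 3. Removing one color

From now on, an expression such as $QY$ denotes a choice of complex in each of the $r$ boxes. Let $R$ be the tensor product over $\Bbbk$ of the rings of §4 for these boxes. Superscripts indicate the box. Put
$$\mathfrak n=(v_l^{j},\,tu_l^{j})_{j,l},\qquad I_l=\mathfrak n+(u_m^{j}:m>l,\ 1\le j\le r).$$
Coefficients with $l>n_j$ are zero. The ideal $\mathfrak n$ is nilpotent, and $I_n=\mathfrak n$. The ideal $I_0$ is generated by all $u_l^j$ and $v_l^j$.

For $0\le i\le k$, form a complex $\mathcal C_i(Y)$ from $\mathcal C(\Lambda)$ as follows:

- insert $QY$ in the boxes;
- delete the belts of colors $1,\dots,i$;
- take the Koszul complex of the dot differences of colors greater than $i$.

Put $M_i(Y)=\mathbb H(\mathcal S,\mathcal C_i(Y))$. It is an $R$-module through the displayed $Q$.

Let $z\in M_{i-1}(Y)$. Projecting away the Koszul factors of color $i$ gives a class $\bar z$ on which all marked dots $\tilde x_p$ of color $i$ act equally. Write $\tilde x$ for one of them, and let $N_i$ be the number of belts of color $i$.

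Over $\mathcal S_i^{\rm low}$ these belts are copies of $B$. Over $\mathcal S_i^{\rm up}$ they are copies of $O$. For each belt, the gluing map $O\to B$ is $\pm w_i^{-n_j}\psi$, because half of the changed crossings have each sign. Remove the belts one at a time, starting next to the box, using $\beta$ and $\alpha$ respectively. This gives
$$y=\beta\bar z\in\mathbb H(\mathcal S_i^{\rm low},\mathcal C_i(Y))\otimes V^{\otimes N_i},\qquad
y'=\alpha\bar z\in\mathbb H(\mathcal S_i^{\rm up},\mathcal C_i(Y))\otimes V^{\otimes N_i}.$$

By Lemma 4.2, $y'=\pm\Pi y$ on the overlap. Here $\Pi$ is a product with one factor $g^j(\tilde x,w_i)^{-1}$ or $g^j(t-\tilde x,w_i)^{-1}$ for each belt, according to its orientation.

Modulo $\mathfrak n$, these factors are $1\mp\tilde x\sum_lu_l^jw_i^{-l}$. All cross terms vanish modulo $\mathfrak n$, since $\tilde x^2=t\tilde x$. Writing $\Pi=\sum_{l\ge0}\Pi_lw_i^{-l}$, we get
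$$\Pi_l\equiv\pm\,\tilde x\,c_{i,l}\pmod{\mathfrak n},\qquad c_{i,l}=\sum_jp_{ij}u_l^j\qquad(l\ge1). \tag{8}$$

Let $\partial$ be the Mayer–Vietoris connecting map for $\mathcal S=\mathcal S_i^{\rm low}\cup\mathcal S_i^{\rm up}$. Define
$$f_m(z)=\partial(w_i^{-1-m}y),\qquad
\delta_i z=\epsilon^{\otimes N_i}\bigl(\tilde x f_0(z)\bigr)\in M_i(Y).$$
These maps are $R$-linear and natural in $Y$.

**Lemma 6.1.** *Let $l\ge1$ and $\rho\in R$. If $\rho I_lz=0$, then $\rho\,c_{i,l}\,\delta_iz=0$.*

*Proof.* The map $\partial$ kills classes that extend over either open set. Hence $f_m=0$ for $m<0$, and $\partial(w_i^{l-1}y')=0$. The latter equation reads
$$\Pi_lf_0(z)+\sum_{m>l}\Pi_mf_{m-l}(z)=0.$$
By (8), $c_{i,l}\tilde xf_0(z)$ is a combination of the classes $f_m(z)$ and $\tilde xf_m(z)$ with coefficients in $I_l$. Multiply by $\rho$ and use $R$-linearity. ∎

**Lemma 6.2.** *There are integers $N$ and $k_0$, with $r\mid k_0$, depending only on the $n_j$ and $\mathbb F$, such that $I_0^N$ kills the image of any composite of $k_0$ consecutive maps $\delta_i$.*

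*Proof.* Suppose $I_l^ez=0$. Annihilators can only grow under the $\delta_i$. By Lemma 6.1 and induction on $m\le e$, once $m$ steps with index congruent to $i$ modulo $r$ have occurred, the class is killed by $c_{i,l}^mI_l^{e-m}$. After $re$ steps it is therefore killed by $c_{1,l}^e,\dots,c_{r,l}^e$.

Since $(p_{ij})$ is invertible over $\mathbb F$,
$$I_{l-1}=I_l+(c_{1,l},\dots,c_{r,l}).$$
So the class is now killed by $I_{l-1}^{(r+1)e}$. Start with the nilpotent ideal $I_n$ and descend to $I_0$. ∎

### Step 4. Lifting

Take $k=2nk_0$. In box $j$, take $Y=Q^{2n_j}$. Let $J\to Y$ be as in §4.3, using the $N$-th powers of the generators. There are $2n$ factors $J_\nu$ in total. Start with the class $\eta z_0\in M_0(Y)$.

After $k_0$ steps, $I_0^N$ kills the class. By Lemma 4.1(2), the action of $R$ through the first $Q$ in a box agrees with its action through the last. The long exact sequence therefore lets us lift the class, replacing the last $Q$ of one box by the corresponding $J_\nu$.

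Apply the next $k_0$ steps to this lift. Lemma 6.2 applies again, since it holds for arbitrary $Y$. We can thus replace another factor, always working from right to left within a box. After $2n$ rounds, naturality shows that
$$\delta_k\cdots\delta_1(\eta z_0)\in\operatorname{im}\bigl(M_k(J)\to M_k(Y)\bigr). \tag{9}$$

Now remove the belts of color 0 using $\epsilon\beta|_{w=0}$. No weights remain, so the result lies in
$$Kh(L;QY)\otimes_{\mathbb F}H^*(\mathcal S,\mathcal O).$$

We compute this class. The Čech description of $\theta_i$ gives $\partial(y/w_i)=\pm\theta_i(y|_{D_i})$. Thus $\delta_i$ restricts to $D_i$, projects away its Koszul factors, applies the chain map $\epsilon^{\otimes N_i}\tilde x\beta|_{w_i=0}$, and then applies $\theta_i$. Since $\theta_i$ acts on a separate tensor factor, it commutes up to sign with the later operations. The result is therefore
$$\pm\,\kappa'\otimes\theta,\qquad\kappa'=\Xi(\eta\kappa_\Lambda).$$
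Here $\Xi:Kh(\Lambda;QY)\to Kh(L;QY)$ puts one dot $\tilde x$ on each color $i\ge1$ and removes every belt by $\epsilon\beta|_{w=0}$.

By Lemma 5.3, $\theta\ne0$. So (9) implies that $\kappa'$ comes from $Kh(L;QJ)$. Applying Proposition 4.4 in each box, it comes from $Kh(L;PQJ)$, and hence from $Kh(L;PQY)$.

The map $\eta:Kh(L;P)\to Kh(L;PQY)$ is an isomorphism by (5), because $P$ is a union of bounded subcomplexes with terms of through-degree 0. We conclude that
$$\kappa'=\eta(\kappa''),\qquad\kappa''\in\operatorname{im}\bigl(Kh(L;P)\to Kh(L)\bigr), \tag{10}$$
with $\kappa''$ homogeneous of the same degree as $\kappa'$.

### Step 5. The lift is a Lee class

Invert $t$. The dots at the $2n$ upper endpoints of the boxes act diagonalizably and commute with the maps in (10). Call a joint eigenvalue *matched* if, in each box, it is constant on the arcs of some matching $a$. Only matched eigenvalues occur in $Kh(L;P)[t^{-1}]$.

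On such an eigenspace of $Kh(L)[t^{-1}]$, the composite of saddles
$$1\to a\bar a\to1 \tag{11}$$
acts as $\pm t^n$, by (F2). This composite factors through $\eta$. Hence $\eta$ is injective on the sum of the matched eigenspaces. The eigenvalue of a Lee class is matched for every $a$, because the strands are oriented alternately.

By (F3), adding the $k$ dots to $\kappa_\Lambda$ gives a Lee class. Apply (11) to it, which multiplies it by $\pm t^n$. By naturality in the box, we may remove the belts at the intermediate stage, where the box contains $a\bar a$. There Lemma 4.2(2) identifies their removal with an ordinary cobordism map, up to a nonzero scalar: slide the belts off $a$ and cap them.

All the cobordisms involved are oriented. By (F3), $t^n\kappa'$ is therefore, after localization, the image under $\eta$ of a Lee class of $L$. Together with (10) and the injectivity just proved, this shows that $\kappa''$ is a Lee class.

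It remains to count degrees. Color $i\ge1$ contributes $2-N_i$ from its punctured sphere, $N_i$ from the counits, and $-2$ from its dot. The total is zero. Color 0 contributes $\chi(F)-2n$, since the counits restore the disks deleted along its belts. Hence, by (7),
$$s(K)-1+\chi(F)-2n=q(\kappa'')\le s(L)-1=-2n.$$
This is $s(K)\le1-\chi(F)$. ∎
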